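\documentclass[12pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}

\title{Local rigidity of hyperbolic manifolds from the lengths of a nowhere dense set of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
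We consider the marked length spectrum of a closed hyperbolic manifold of dimension $n\geq 3$, restricted to the closed geodesics that avoid a small open subset of the unit tangent bundle. We prove that these lengths determine the hyperbolic metric among nearby Riemannian metrics. In dimension three, the lengths of the elements of a suitable quasiconvex subgroup of infinite index already suffice.
\end{abstract}

\section{Introduction}

Let $(M,g_0)$ be a closed connected real hyperbolic manifold of dimension $n$, with fundamental group $\Gamma$, unit tangent bundle $T^1M$ and geodesic flow $\varphi_t$. If $g$ is a negatively curved metric on $M$, each nontrivial conjugacy class $\gamma$ of $\Gamma$ is represented by a unique closed $g$-geodesic, whose length we call $\ell_g(\gamma)$. The function $\ell_g$ is the marked length spectrum of $g$. Its derivative at $g_0$ in the direction of a symmetric $2$-tensor field $f$ is one half of the ray transform
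\[
If(\gamma)=\int_0^{\ell_{g_0}(\gamma)} f(\dot c(t),\dot c(t))\,dt,
\]
where $c$ is the closed $g_0$-geodesic in the class $\gamma$. This transform annihilates the potential fields, that is, the Lie derivatives of $g_0$. It therefore sees only the solenoidal (divergence free) part of $f$.

Burns and Katok \cite{BK} conjectured that $\ell_g$ determines $g$ up to isometry. This was proved for surfaces by Otal \cite{Otal90} and Croke \cite{Croke}, for locally symmetric metrics by Hamenst\"adt \cite{Ham} using \cite{BCG}, and locally in all dimensions by Guillarmou and Lefeuvre \cite{GL}. Our concern is the incomplete data problem, in which $\ell_g$ is known only on a set $E$ of conjugacy classes. The question of which sets $E$ suffice is stated, for instance, in \cite{CR}.

Many sufficient sets are known. They include a fixed homology class \cite{GRH}, a subgroup whose limit set is the whole sphere at infinity \cite{Hao,WXY}, and sets that are large in the sense of counting \cite{Sawyer,DMR,CR,Can26}. Cantrell \cite{Can23} showed that a sufficient set can also be arbitrarily sparse. Finitely many closed geodesics determine the remaining lengths approximately \cite{Butt,CR2}, and the same holds for the linear problem \cite{GoL}.

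The arguments behind these results rest on the hyperbolicity of the flow or of the group. Such arguments cannot give exact rigidity when the closed geodesics in $E$ fail to be dense in $T^1M$, because for those sets rigidity is false among Finsler metrics (Remark \ref{rem:scope}). The known examples in this range are negative. The geodesics that miss a ball of $M$ do not determine the metric \cite{Can23}, and finitely generated subgroups of infinite index do not determine a point of Outer Space (see the account in \cite{Can26}). To our knowledge it has been open whether any non-dense set of closed geodesics, and in particular a quasiconvex subgroup of infinite index, can determine a Riemannian metric even locally.

In this article we show that both can, for hyperbolic metrics in dimension $n\geq 3$. The reason is that the space of geodesics then has larger dimension than $M$, so that the ray transform satisfies the differential equations of John \cite{John}. For lines in Euclidean space this redundancy allows one to reconstruct from smooth subfamilies of lines; see \cite{Tuy,GU}. Our family of geodesics is instead a fractal of measure zero with holes at every scale. The main step is a stable unique continuation estimate for John's equations from such a set.

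Several ingredients come from elsewhere. The passage from a linear estimate to local rigidity follows \cite{GL}, and uses the normal operator of Guillarmou \cite{Gui}. We avoid the holes by nested choices of balls, as in the games of Schmidt \cite{Schmidt} and McMullen \cite{McM}. The iteration of an $L^2$ estimate over scales is in the spirit of the fractal uncertainty principle \cite{BD}.

In \S\ref{sect:prelim} we collect the results that we quote and state our theorems. John's equations are derived in \S\ref{sect:john}. The unique continuation estimate is formulated in \S\ref{sect:norm} and proved in \S\ref{sect:main}. We deduce a criterion for local rigidity in \S\ref{sect:rigidity}, and verify it for two families of examples in \S\ref{sect:examples}.

\section{Preliminary definitions and statement of the main results}\label{sect:prelim}

From now on $n\geq 3$ and $d=n-1$. We write $\Hb$ for the universal cover of $(M,g_0)$, $\dist$ for its distance function, and $\gamma^{-},\gamma^{+}\in\partial\Hb$ for the repelling and attracting fixed points of $\gamma\in\Gamma\setminus\{1\}$. Tensor fields are smooth, symmetric and of order two. They are also regarded as functions $v\mapsto f(v,v)$ on the unit tangent bundle.

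\subsection{Cross ratios and the normal operator}

Let $f$ be a tensor field on $\Hb$ with $\|f\|_{C^1}<\infty$, and let $If(x,y)$ be its integral over the segment $[x,y]$. For $a,a',b,b'\in\partial \Hb$ with $\{a,a'\}\cap\{b,b'\}=\emptyset$, put
\begin{equation}\label{eq:cr}
[a,a';b,b']_f=\lim\big(If(x,y)+If(x',y')-If(x,y')-If(x',y)\big)
\end{equation}
as $(x,x',y,y')\to(a,a',b,b')$. The limit exists because asymptotic rays approach each other exponentially. If $g$ is a negatively curved metric on $M$, the same limit with the distance $d_g$ on $\Hb$ in place of $If$ is the cross ratio $\cro_g(a,a';b,b')$. Both are continuous, and additive in each pair of variables. We use the following known facts.

\begin{enumerate}
\item[(P1)] \cite{Otal92,Kim} If $\gamma_1,\gamma_2\in\Gamma$ have four distinct fixed points, then
\[
\cro_g(\gamma_1^-,\gamma_2^-;\gamma_1^+,\gamma_2^+)=\lim_{k\to\infty}\big(\ell_g(\gamma_1^k)+\ell_g(\gamma_2^k)-\ell_g(\gamma_1^k\gamma_2^k)\big).
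\]
The reason is that, for large $k$, the closed geodesic of $\gamma_1^k\gamma_2^k$ is exponentially close to a concatenation of long pieces of the geodesics $(\gamma_1^-,\gamma_2^+)$ and $(\gamma_2^-,\gamma_1^+)$. Hence the same formula holds with $[\,\cdot\,]_f$ and $If$ in place of $\cro_g$ and $\ell_g$.
\item[(P2)] \cite{CS} A solenoidal field on $M$ with $If(\gamma)=0$ for all $\gamma$ is zero.
\item[(P3)] \cite{Gui}, \cite[Proposition 3.2]{GL} For $u,\psi\in C^\infty(T^1M)$ with $\int u=0$, let $\la\Pi u,\psi\ra=\int_\Rb\la u\circ\varphi_t,\psi\ra\,dt$, and let $\Pi 1=0$. The operator $\Pi_2$ on tensor fields given by $\la\Pi_2f,h\ra=\la\Pi f,h\ra$ is pseudodifferential of order $-1$. There are a pseudodifferential operator $Q$ of order $1$ and a smoothing operator $Q'$ such that $Q\Pi_2f=f+Q'f$ for solenoidal $f$.
\item[(P4)] \cite{CDS,GL} Let $k\geq 2$. If a smooth metric $g$ is close to $g_0$ in $C^{k+1}$, there is a diffeomorphism $\phi$ isotopic to the identity such that $\phi^*g-g_0$ is solenoidal and small in $C^k$.
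\end{enumerate}

\subsection{Statement of the main results}

\begin{definition}
A set $E$ of conjugacy classes of $\Gamma$ is \emph{locally rigid} if the following two statements hold.
\begin{enumerate}
\item There are $k_0$ and $\delta>0$ such that every smooth metric $g$ with $\|g-g_0\|_{C^{k_0}}<\delta$ and $\ell_g=\ell_{g_0}$ on $E$ is the pullback of $g_0$ by a diffeomorphism isotopic to the identity.
\item Every tensor field $f$ on $M$ with $If=0$ on $E$ is potential.
\end{enumerate}
\end{definition}

For an open set $U\subset T^1M$, let $E_U$ consist of the classes whose closed $g_0$-geodesic has no velocity vector in $U$. A vector $v_0$ is recurrent if it is a limit point of $\varphi_tv_0$ as $t\to+\infty$. Periodic vectors are recurrent, and so is almost every vector.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a closed hyperbolic manifold of dimension $n\geq3$.
\begin{enumerate}
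\item[(a)] Every recurrent vector in $T^1M$ has an open neighborhood $U$ such that $E_U$ is locally rigid.
\item[(b)] Suppose that $n=3$, or that $M$ contains a closed immersed totally geodesic hypersurface. Then $\Gamma$ has a quasiconvex subgroup $H$ of infinite index such that the classes of the nontrivial elements of $H$ form a locally rigid set.
\end{enumerate}
\end{theorem}

Closeness to $g_0$ can be replaced by a priori bounds.

\begin{corollary}\label{cor}
Let $\mathcal G$ be a set of negatively curved metrics on $M$ which is compact in the $C^\infty$ topology. There is a nonempty open set $U\subset T^1M$ such that every $g\in\mathcal G$ with $\ell_g=\ell_{g_0}$ on $E_U$ is isometric to $g_0$.
\end{corollary}

\begin{remark}\label{rem:scope}
\begin{enumerate}
\item In both parts of Theorem \ref{thm:main}, the closed geodesics in question lie in a proper closed invariant subset of $T^1M$. Such a subset is nowhere dense and has Liouville measure zero.
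\item The theorem is false for Finsler metrics. Increase the norm of $g_0$ slightly on some rays through $U$, and leave it unchanged on all other rays. The minimal lengths of the classes in $E_U$ are unchanged, while those of some other classes increase.
\item The proof needs $n\geq 3$ and constant curvature of $g_0$. We make no claim about surfaces, about reference metrics of variable curvature, or about global rigidity without a priori bounds.
\end{enumerate}
\end{remark}

Both parts of Theorem \ref{thm:main} follow from one criterion.

\begin{definition}\label{def:sparse}
A closed set $Y\subset\Hb$ is \emph{$(R,L)$-sparse} if, for every $y$ with $\dist(y,Y)\geq R$, the set $Y\cap B(y,L)$ lies in the union of two cones with vertex $y$ and angular radius $e^{-R/2}$. We write $Z(Y)\subset\partial\Hb$ for the set of endpoints of geodesic rays disjoint from $Y$.
\end{definition}

\begin{definition}\label{def:complete}
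A set $E$ of conjugacy classes is \emph{$(R,L)$-complete} if for every $o\in\Hb$ there is an $(R,L)$-sparse set $Y_o$ with $\dist(o,Y_o)\geq L$ and the following property. Every quadruple of distinct points of $Z(Y_o)$ is a limit of quadruples $(\gamma_1^-,\gamma_2^-;\gamma_1^+,\gamma_2^+)$ such that the classes of $\gamma_1^k$, $\gamma_2^k$ and $\gamma_1^k\gamma_2^k$ belong to $E$ for all large $k$.
\end{definition}

\begin{theorem}\label{thm:criterion}
For every sufficiently large $R$ there is $L$, depending only on $n$ and $R$, such that every $(R,L)$-complete set is locally rigid.
\end{theorem}

Here is the plan of the proof. By (P1), the data determine the cross ratios on $Z(Y_o)$. We measure the function \eqref{eq:cr} in a weighted Besov norm $S$. Away from $Y_o$, a test function can be replaced by point masses on $Z(Y_o)$, with an error that is a small multiple of $S$. Near $Y_o$, John's equations carry the function away from the holes, one scale at a time, and the weight pays for the loss. This bounds $S$ by $S/2$ plus the data.

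\section{John's equations for the cross ratio}\label{sect:john}

A \emph{frame} is an isometric identification of $\Hb$ with the half-space $\Rb^d\times(0,\infty)$. Its \emph{center} is the point $o_*=(0,1)$. Let $\iota$ be the inversion in the unit sphere, which is an isometry fixing $o_*$. For $z=(a,b)\in\Rb^d\times\Rb^d$ we use the norm $|z|=\max(|a|,|b|)$. If $|z|<1$, we identify $z$ with the geodesic from $a$ to $\iota b$ and put
\[
F(a,b)=[0,a;\infty,\iota b]_f.
\]
Then
\[
F(a,b)+F(a',b')-F(a,b')-F(a',b)=[a,a';\iota b,\iota b']_f .
\]
So the pairing of $F$ with a product of two measures of total mass zero involves only cross ratios, and does not depend on the frame.

\begin{lemma}\label{lem:john}
Let $\|f\|_{C^1}<\infty$.
\begin{enumerate}
\item[(a)] If $|a|,|a'|,|b|,|b'|\leq1/2$, then $|[a,a';\iota b,\iota b']_f|\leq C\|f\|_{C^1}(|a-a'|\,|b-b'|)^{1/2}$.
\item[(b)] There are a local diffeomorphism $\Phi(z)=(p,q)=z+O(|z|^3)$ and a smooth function $\varrho(z)>0$, independent of $f$ and the frame, with the following property. Put $\Jc_{ij}=\partial_{p_i}\partial_{q_j}-\partial_{p_j}\partial_{q_i}$. For all continuous functions $h_1(a)$ and $h_2(b)$,
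\[
\Jc_{ij}^3\big((\varrho\,(F+h_1+h_2))\circ\Phi^{-1}\big)=0
\]
in the sense of distributions, in a fixed neighborhood of the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $r=(|a-a'||b-b'|)^{1/2}$. Cut each of the four geodesics at its point nearest to $o_*$, and pair the eight resulting rays according to their endpoints. This bounds the cross ratio by $C\|f\|_{C^1}$. If $r$ is small, first change the frame so that all four coordinates are $O(r)$. The paired rays then start $O(r)$ apart and approach each other exponentially, which gives the bound $Cr\|f\|_{C^1}$.

(b) Use the Klein model $\{(y,s)\in\Rb^d\times\Rb: N(y,s)>0\}$, where $N=s(1-s)-|y|^2$. The ideal points $a$ and $\iota b$ become $(a,|a|^2)/(1+|a|^2)$ and $(b,1)/(1+|b|^2)$. The line through them is $x(s)=((1-s)p+sq,s)$, where
\[
p=\frac{a-|a|^2b}{1-|a|^2|b|^2},\qquad q=\frac{b-|b|^2a}{1-|a|^2|b|^2}.
\]
This defines $\Phi$. Hyperbolic arclength on the line is $\varrho\,ds/N(x(s))$, where $2\varrho$ is the square root of the discriminant of the quadratic polynomial $N(x(s))$. For compactly supported $f$ it follows that
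\[
\varrho\, If=\int N(x(s))\,f_{x(s)}\big((q-p,1),(q-p,1)\big)\,ds .
\]
For fixed $s$, take $y=(1-s)p+sq$ and $v=q-p$ as variables. Then $\Jc_{ij}=\partial_{y_i}\partial_{v_j}-\partial_{y_j}\partial_{v_i}$. The integrand is a polynomial of degree two in $v$, so $\Jc_{ij}^3$ annihilates it.

Next let $\chi_T=\chi_0(\dist(o_*,\cdot)-T)$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Let $h$ be a smooth function on $\partial\Hb$, extended to be constant on rays from $o_*$. As $T\to\infty$, the ray transforms of the fields $-h\,\chi_0'(\dist(o_*,\cdot)-T)\,g_0$ converge locally uniformly to $h(a)+h(\iota b)$. Hence continuous functions of $a$ alone, or of $b$ alone, satisfy the equation. Finally, the pairing of rays in (a) shows that
\begin{equation}\label{eq:trunc}
F(a,b)=\lim_{T\to\infty}\big(F_T(a,b)-F_T(a,0)-F_T(0,b)+F_T(0,0)\big),\qquad F_T=I(\chi_Tf),
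\end{equation}
locally uniformly. So $F$ satisfies the equation as well.
\end{proof}

\section{A weighted norm adapted to sparse sets}\label{sect:norm}

In this section and the next, $f$ is a tensor field on $\Hb$ with $\|f\|_{C^1}<\infty$. For every $o\in\Hb$ we are given an $(R,L)$-sparse set $Y_o$ with $\dist(o,Y_o)\geq L$. Put
\[
\theta=1/8,\qquad \tau=d+1 .
\]
Constants $C$ in these two sections never depend on $f$, the frame or $o$. Except in the statement of Proposition \ref{prop:main}, they do not depend on $R$ or $L$ either.

Fix a frame and one of the sets $Y=Y_o$. The function $V(y)=\min\{1,\max\{0,R+1-\dist(y,Y)\}\}$ is $1$-Lipschitz. For $a,b\in\Rb^d$ and $0<t\leq1$, define
\[
\om_-(a,t)=\exp\Big(\tau\int_t^1V(a,s)\frac{ds}s\Big),\qquad \om_+(b,t)=\exp\Big(\tau\int_t^1V(\iota(b,s))\frac{ds}s\Big),
\]
and $W_\pm=t^\theta\om_\pm$. Replacing $Y$ by $\iota Y$ interchanges the two signs, so we omit the sign in statements about one variable. Since $|V(a,s)-V(a',s)|\leq\min\{1,|a-a'|/s\}$, for $t'\leq t$ we have
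\begin{equation}\label{eq:tempered}
1\leq\om(a,t)\leq\om(a,t')\leq (t/t')^\tau\om(a,t),\qquad \om(a',t)\leq C\Big(1+\frac{|a-a'|}t\Big)^{\tau}\om(a,t).
\end{equation}

An \emph{atom at $(a,t)$} is a function $\alpha\in C^\infty(\Rb^d)$ supported in the closed ball $B(a,t)$, with $\int\alpha=0$ and $|\partial^j\alpha|\leq t^{-d-|j|}$ for $|j|\leq\tau+1$. Define
\[
S=\sup\frac{|\la F,\alpha\otimes\beta\ra|}{W_-(0,r)\,W_+(0,r)},\qquad
\Dc=\sup\frac{|[a,a';\iota b,\iota b']_f|}{(|a-a'|\,|b-b'|)^\theta}.
\]
Both suprema are taken over all frames and all sets $Y_o$. In the first, $r\leq 1/100$ and $\alpha,\beta$ are atoms at $(0,r)$. In the second, $|a|,|a'|,|b|,|b'|\leq1/2$ and $a,a',\iota b,\iota b'$ are distinct points of $Z(Y_o)$. Both quantities are finite by Lemma \ref{lem:john}(a).

\begin{proposition}\label{prop:main}
For every sufficiently large $R$ there are $L$ and $C$, depending only on $n$ and $R$, such that $S\leq C\Dc$.
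\end{proposition}

The proof is given in \S\ref{sect:main}. It needs four lemmas. For a finite signed measure $\mu$ on $B(0,1/2)\subset\Rb^d$, let $\|\mu\|_\pm\in[0,\infty]$ be the supremum of $|\la h,\mu\ra|$ over all continuous $h$ such that $|\la h,\alpha\ra|\leq W_\pm(a,t)$ for every atom $\alpha$ at a point $(a,t)$ with $|a|,t\leq1/4$. This seminorm is subadditive under weakly convergent sums and integrals.

\begin{lemma}\label{lem:bilinear}
If $\|\mu\|_-$ and $\|\mu'\|_+$ are finite, then $|\la F,\mu\otimes\mu'\ra|\leq CS\|\mu\|_-\|\mu'\|_+$.
\end{lemma}

\begin{proof}
By the definition of the seminorms, applied in each variable in turn, it suffices to prove that
\[
|\la F,\alpha\otimes\beta\ra|\leq CS\,W_-(a,t)W_+(b,t')
\]
for atoms at $(a,t)$ and $(b,t')$ with $|a|,|b|,t,t'\leq1/4$. For any fixed $c>0$, an atom is a bounded linear combination of boundedly many atoms whose radius is $c$ times as large and whose centers lie in the original ball. To see this, use a partition of unity and transfer mass between overlapping pieces. So we may assume that $t,t'$ are small and $|a|,|b|\leq1/2$.

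Choose an isometry, from a fixed compact set, which sends $a$ to $0$ and $\iota b$ to $\infty$. It carries $\alpha$ and $\beta$, viewed as measures, to bounded multiples of atoms at $(0,Ct)$ and $(0,Ct')$. A dilation by $\sqrt{t'/t}$ then makes both radii equal to $r=C\sqrt{tt'}\leq1/100$.

It remains to compare the weights. The vertical rays that define $\om_-(a,t)$ and $\om_+(b,t')$ approach the geodesic from $a$ to $\iota b$ exponentially. Hence $\log(\om_-\om_+)$ equals, up to a bounded error, the integral of $\tau V$ along this geodesic between the points nearest to $(a,t)$ and $\iota(b,t')$. The same is true in the new frame.
\end{proof}

Fix a smooth probability density $\nu$ and a smooth cutoff $\chi$, both supported in $B(0,1/10)$, with $\chi=1$ on $B(0,1/20)$. For a function $h$ put $h_{a,t}=t^{-d}h((\cdot-a)/t)$. Define
\[
\Theta\psi=\chi\psi-\Big(\int\chi\psi\Big)\nu,\qquad \la G,\psi\otimes\psi'\ra=\la F,\Theta\psi\otimes\Theta\psi'\ra .
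\]
Thus $G=\chi(a)\chi(b)(F+h_1(a)+h_2(b))$ for certain continuous $h_1,h_2$. The function $\Theta\psi$ is $C\|\psi\|_{C^{\tau+1}}$ times an atom at $(0,1/4)$. Lemma \ref{lem:bilinear} therefore gives
\begin{equation}\label{eq:weak}
|\widehat G(\zeta)|\leq CS(1+|\zeta|)^{2\tau+2}.
\end{equation}
Fix an even function $\rho\in C_c^\infty(\Rb^d)$ which equals $1$ for $|\xi|\leq1$ and $0$ for $|\xi|\geq2$. Given $r$ and $K\geq2$, let $\Delta_K=\rho(rD)_K-\rho(KrD)$, where $D=-i\partial$ and $\rho(rD)_K=\rho(rD/K)$.

\begin{lemma}\label{lem:band}
\begin{enumerate}
\item[(a)] Let $h$ be a Schwartz function with $\int h=0$, let $a\in\Rb^d$ and $t\leq1$. Then $h_{a,t}=\sum_{k\geq0}c_k\alpha_k$, where $\alpha_k$ is an atom at $(a,2^kt)$, $|c_k|\leq C_m2^{-mk}$ for every $m$, and $\|\Theta\alpha_k\|\leq C2^{k\theta}W(a,t)$. In particular $\|\Theta h_{a,t}\|\leq CW(a,t)$.
\item[(b)] If $\alpha$ is an atom at $(0,r)$ and $Kr\leq1$, then $\|\Theta(\alpha-\Delta_K\alpha)\|\leq CK^{-1/2}W(0,r)$, with $C$ independent of $K$.
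\end{enumerate}
\end{lemma}

\begin{proof}
(a) Cut $h$ into dyadic annuli and correct the integrals by a telescoping sum of dilates of $\nu$. This gives the expansion. Now let $\alpha$ be an atom at $(a,s)$, where $s=2^kt$. If $s\geq1/20$, then $\|\Theta\alpha\|\leq C\leq Cs^\theta$, which suffices. If $s<1/20$ and $\Theta\alpha\neq0$, then $|a|\leq 3/20$ and $c=\int\chi\alpha=O(s)$. Write
\[
\Theta\alpha=(\chi\alpha-c\,\nu_{a,s})+c\,(\nu_{a,s}-\nu).
\]
The first term is a bounded multiple of an atom at $(a,s)$. The difference $\nu_{a,s}-\nu$ telescopes into bounded multiples of atoms at the points $(a,2^js)$ with $2^js\leq 1/4$, and one atom at $(0,1/4)$. So its seminorm is at most $C\om(a,s)$. Thus $\|\Theta\alpha\|\leq CW(a,s)\leq C2^{k\theta}W(a,t)$.

(b) We have $\rho(KrD)\alpha=K^{-1}h_{0,Kr}$, with $h$ in a bounded set of Schwartz functions of integral zero. By (a), this term contributes at most $CK^{\theta-1}W(0,r)$.

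The function $\alpha-\rho(rD/K)\alpha$ is the sum of the Littlewood--Paley pieces $\alpha_t$ of $\alpha$ at the scales $t=2^{-j}r/K$, $j\geq1$. Each piece can be written as $\int\alpha_t(x)h_{x,t}\,dx$ with a fixed Schwartz function $h$ of integral zero. Moreover
\[
|\alpha_t(x)|\leq C_m(t/r)^{\tau+1}r^{-d}(1+|x|/r)^{-m},\qquad W(x,t)\leq C(r/t)^\tau(1+|x|/r)^\tau W(0,r).
\]
By (a), the piece contributes at most $C(t/r)W(0,r)$. We sum over $j$.
\end{proof}

The sparseness of $Y$ enters only through the next lemma.

\begin{lemma}\label{lem:escape}
For every $\Lambda\geq10$ there is $C_1$ such that the following holds if $R$ is large in terms of $\Lambda$, and $L$ is large in terms of $R$. Let $t\leq1$ and $\dist((a,t),Y)\geq R$. Then there are two \emph{exceptional points} $e_1,e_2\in\Rb^d$ such that the conditions
\[
|a'-a|\leq\Lambda t,\qquad |a'-e_1|\geq t,\qquad |a'-e_2|\geq t,\qquad te^{-L/3}\leq t'\leq t
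\]
imply
\[
\dist((a',t'),Y)\geq R+\log(t/t')-C_1,\qquad \om(a',t')\leq C(\Lambda)\,\om(a,t).
\]
\end{lemma}

\begin{proof}
For the first inequality we normalize $a=0$, $t=1$. Put $y=(0,1)$ and $y'=(a',t')$, and let $y''\in Y$. If $\dist(y,y'')\geq L$, then $\dist(y',y'')\geq 2L/3-C(\Lambda)\geq R+L/3$.

Otherwise $y''$ lies in one of the two cones of Definition \ref{def:sparse}, at distance at least $R$ from $y$. In the ball model centered at $y$, this part of a cone is within Euclidean distance $Ce^{-R/2}$ of a boundary point. So, for large $R$, in the half-space it either lies outside the Euclidean ball of radius $4\Lambda$, or lies within Euclidean distance $1/2$ of a point $e_j\in\Rb^d$. In the former case we choose $e_j$ arbitrarily. In both cases $|y'-y''|\geq c(\Lambda)|y-y''|$. Recall that $\cosh\dist-1$ is the squared Euclidean distance divided by twice the product of the heights. Therefore
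\[
\cosh\dist(y',y'')-1\geq c(\Lambda)^2(\cosh R-1)/t',
\]
which proves the first inequality. It implies that $V(a',s)=0$ for $te^{-L/3}\leq s\leq te^{-C_1-1}$. The second inequality now follows from \eqref{eq:tempered}.
\end{proof}

In the next lemma, $\Lambda$ is fixed, $R$ and $L$ are large as above, and constants may depend on $\Lambda$.

\begin{lemma}\label{lem:quad}
Let $\alpha,\beta$ be atoms at $(a,t)$ and $(b,t')$, with $|a|,|b|,t,t'\leq1/50$, and let $t_*\leq\min(t,t')$. Suppose that for all $a'\in B(a,t)$ and $b'\in B(b,t')$, the points $(a',t_*)$ and $\iota(b',t_*)$ are at distance at least $R$ from $Y$, and that $\om_-(a',t_*)\leq A_-$ and $\om_+(b',t_*)\leq A_+$. Then
\[
|\la F,\alpha\otimes\beta\ra|\leq C(tt')^\theta\Big(\Dc+\Big(\frac{t_*}{\min(t,t')}\Big)^{\theta}A_-A_+S\Big).
\]
\end{lemma}

\begin{proof}
We first show that for each $a'\in B(a,t)$ there is $x\in Z(Y)$ with
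\begin{equation}\label{eq:node}
|x-a'|\leq4t_*,\qquad W_-(x,s)\leq C(s/t_*)^{\theta/2}\,t_*^\theta A_-\quad\text{for }s\leq t_*.
\end{equation}
Put $x_0=a'$ and $t_k=t_*e^{-kL/3}$. Suppose that $\dist((x_k,t_k),Y)\geq R$. Choose $x_{k+1}$ within $3t_k$ of $x_k$, at distance at least $t_k$ from the two exceptional points of $(x_k,t_k)$. By Lemma \ref{lem:escape}, $\dist((x_{k+1},t_{k+1}),Y)\geq R$, so the construction continues.

The points $x_k$ converge to a point $x$ with $|x-x_k|\leq4t_k$. For $t_{k+1}\leq s\leq t_k$, the point $(x,s)$ is within distance $4$ of $(x_{k+1},s)$. Hence $\dist((x,s),Y)\geq R-C_1-4>0$, so $x\in Z(Y)$. Also $\om_-(x,s)\leq C^{k+1}A_-$. Since $C^k\leq(t_*/s)^{\theta/2}$ for large $L$, we obtain \eqref{eq:node}.

Now use a partition of unity to write $\alpha$ as a sum of $O((t/t_*)^d)$ functions $\alpha_i$, supported in balls $B(a_i,t_*)$ with $a_i\in B(a,t)$. Let $c_i=\int\alpha_i$, so that $c_i=O((t_*/t)^d)$ and $\sum c_i=0$. Let $\hat a_i\in Z(Y)$ be the point given by \eqref{eq:node} for $a'=a_i$, and put $\mu=\sum c_i\delta_{\hat a_i}$. The function $\alpha_i-c_i\nu_{\hat a_i,t_*}$ is $C(t_*/t)^d$ times an atom at $(a_i,5t_*)$. The measure $\nu_{\hat a_i,t_*}-\delta_{\hat a_i}$ telescopes into bounded multiples of atoms at the points $(\hat a_i,2^{-k}t_*)$, $k\geq0$. By \eqref{eq:node},
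\[
\|\alpha-\mu\|_-\leq Ct_*^\theta A_-,\qquad \|\alpha\|_-+\|\mu\|_-\leq Ct^\theta A_- .
\]
Construct $\mu'$ from $\beta$ in the same way. The measures $\mu$ and $\mu'$ have total mass zero and bounded variation, and their supports have diameters $O(t)$ and $O(t')$. Hence $|\la F,\mu\otimes\mu'\ra|\leq C(tt')^\theta\Dc$. We apply Lemma \ref{lem:bilinear} to the remaining terms $(\alpha-\mu)\otimes\beta$ and $\mu\otimes(\beta-\mu')$.
\end{proof}

\section{Unique continuation from the complement of a sparse set}\label{sect:main}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix a frame, a set $Y=Y_o$, a radius $r\leq1/100$ and atoms $\alpha,\beta$ at $(0,r)$. For $z=(a,b)$ write $\om(z,t)=\om_-(a,t)\om_+(b,t)$. Since $S<\infty$, it is enough to prove that
\begin{equation}\label{eq:goal}
|\la F,\alpha\otimes\beta\ra|\leq\big(\tfrac12S+C_2\Dc\big)\,r^{2\theta}\om(0,r),
\end{equation}
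with $C_2$ depending only on $n$ and $R$. We choose the parameters in this order: first $K$; then $\kappa,\lambda,\Lambda,r_0,r_1$; then $R$; then a number $N\geq2$; and finally $L$. After Step 1, constants $C$ may depend on $K$, but not on $R$, $N$ or $L$. In Steps 1--5 we assume that $r\leq r_1/N$, where $r_1\leq1/K$.

\medskip\noindent\emph{Step 1. Reduction to a frequency band.}
We have $\la F,\alpha\otimes\beta\ra=\la G,\alpha\otimes\beta\ra$. By Lemmas \ref{lem:bilinear} and \ref{lem:band}(b), we can fix $K$, depending only on $n$, so that
\begin{equation}\label{eq:step1}
|\la F,\alpha\otimes\beta\ra|\leq\tfrac14S\,r^{2\theta}\om(0,r)+C\sup_{|z|\leq r}|u_1(z)|,\qquad u_1=(\Delta_K\otimes\Delta_K)G.
\end{equation}

\medskip\noindent\emph{Step 2. Passage to the coordinates of Lemma \ref{lem:john}.}
Let
\[
\Omega_j=\{(\xi,\eta):1/(jK)\leq|\xi|,|\eta|\leq2jK\}.
\]
As a function of $r$ times the frequency, the symbol of $\Delta_K\otimes\Delta_K$ is supported in $\Omega_1$, and that of $\Delta_{8K}\otimes\Delta_{8K}$ equals $1$ on $\Omega_4$. Choose a smooth $\sigma$ supported in $\Omega_3$ and equal to $1$ on $\Omega_2$.

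Put $l_{ij}=\xi_i\eta_j-\xi_j\eta_i$. Since $d\geq2$, for any nonzero $\xi$ and $\eta$ there are $i<j$ with $(\xi_i,\xi_j)\neq0$ and $(\eta_i,\eta_j)\neq0$. So there are $\kappa\in(0,1)$ and functions $\sigma_{ij}\in C_c^\infty(\Rb^{2d})$ such that $\sum\sigma_{ij}=1$ on $\Omega_3$ and
\[
\kappa\leq|\partial_\xi l_{ij}|\leq1/\kappa,\qquad \kappa\leq|\partial_\eta l_{ij}|\leq1/\kappa\qquad\text{on }\operatorname{supp}\sigma_{ij}.
\]
Set $\lambda=100/\kappa^2$ and $\Lambda=\lambda^6$.

For small $r_0\leq1/50$, cutting off the cubic terms extends the restriction of $\Phi$ to $|z|\leq r_0$ to a diffeomorphism of $\Rb^{2d}$ which is the identity outside a compact set and satisfies $\|d\Phi-\mathrm{Id}\|=O(r_0^2)$. We keep the name $\Phi$. We choose $r_0$ so that $\|d\Phi-\mathrm{Id}\|\leq\kappa^2/100$, and so that the action of $\Phi^{\pm1}$ on covectors maps each $\Omega_j$, $j\leq3$, into the interior of $\Omega_{j+1}$. Extend $\varrho$ to a smooth positive function which is constant outside a compact set. Put $r_1=\min\{r_0/(100\Lambda),1/K\}$ and
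\[
\widetilde G=(\varrho G)\circ\Phi^{-1},\qquad \widetilde u=\sigma(rD)\widetilde G,\qquad u=\widetilde u\circ\Phi,\qquad u_2=(\Delta_{8K}\otimes\Delta_{8K})G.
\]
By Lemma \ref{lem:john}, $\Jc_{ij}^3\widetilde G=0$ on the ball of radius $r_0/2$.

A composition of semiclassical operators with disjoint frequency supports, one of them compact, is smoothing and $O(r^\infty)$ \cite[Chapters 4 and 9]{Zw}. We apply this to $(\Delta_K\otimes\Delta_K)\varrho^{-1}\Phi^*(1-\sigma(rD))$ and to $\sigma(rD)(\Phi^{-1})^*\varrho\,(1-\Delta_{8K}\otimes\Delta_{8K})$. Together with \eqref{eq:weak}, this gives for every $m$
\begin{equation}\label{eq:transfer}
|u_1|\leq C_m\,k_m*|u|+C_mr^mS,\qquad |u|\leq C_m\,k_m*|u_2|+C_mr^mS,
\end{equation}
where $k_m(z)=r^{-2d}(1+|z|/r)^{-m}$.

The kernel of $\Delta_{8K}$ is the rescaling by $r$ of a fixed Schwartz function of integral zero. By Lemmas \ref{lem:bilinear} and \ref{lem:band}(a), $|u_2(z)|\leq CSr^{2\theta}\om(z,r)$ for all $z$. By \eqref{eq:transfer} and \eqref{eq:tempered}, $u$ obeys the same bound. Another use of \eqref{eq:tempered} shows that, for $r\leq t\leq 1$ and a sufficiently large fixed $m$,
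\begin{equation}\label{eq:tail}
r^mS+\int r^{-2d}\Big(\frac{t+|z-z'|}{r}\Big)^{-m}(|u|+|u_2|)(z')\,dz'\leq C\Big(\frac rt\Big)^{d+2}S\,r^{2\theta}\om(z,t).
\end{equation}

\medskip\noindent\emph{Step 3. Propagation away from the exceptional points.}
Call $(z,t)$ \emph{free} if $(a,t)$ and $\iota(b,t)$ are both at distance at least $R$ from $Y$. Put
\[
A(z,t)=\Big(t^{-2d}\int_{|z'-z|\leq t}|u(z')|^2\,dz'\Big)^{1/2}.
\]
Let $(z,t)$ be free, with
\begin{equation}\label{eq:range}
Nr\leq t\leq r_1,\qquad |z|\leq2\Lambda(r_1-t).
\end{equation}
Lemma \ref{lem:escape} gives two exceptional points for $a$ and two for $b$. The five intervals $[\kappa s/5,8s/\kappa]$ with $s=\lambda^jt$, $1\leq j\leq5$, are disjoint. Fix such an $s$ for which the interval contains none of the four distances from $a$ or $b$ to its exceptional points. Let
\[
\Sigma=\{(a',b'):\ \kappa s/4-t\leq|a'-a|,\,|b'-b|\leq7s/\kappa+t\}.
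\]
Both coordinates of any point within distance $t$ of $\Sigma$ satisfy the hypotheses of Lemma \ref{lem:escape}. We claim that
\begin{equation}\label{eq:prop}
A(z,t)\leq C\Big(t^{-2d}\int_\Sigma|u|^2\Big)^{1/2}+C\Big(\frac rt\Big)^{d+2}S\,r^{2\theta}\om(z,t).
\end{equation}

Fix $i<j$, and consider the unitary group $P_s=\exp(\sqrt{-1}\,s\,r^{-1}l_{ij}(rD))$. For $s\geq r$, integration by parts shows that the convolution kernel of $P_s\sigma_{ij}(rD)$ at $w=(p,q)$ is bounded by
\begin{equation}\label{eq:kernel}
C_mr^{-2d}\big((s+|w|)/r\big)^{-m}\qquad\text{unless}\quad \kappa s/2\leq|p|,|q|\leq2s/\kappa.
\end{equation}
Indeed, outside this region the gradient $w+s\nabla l_{ij}$ of the phase has size at least $c(s+|w|)$. Now use the identity
\[
1=3P_s-3P_{2s}+P_{3s}+(1-P_s)^3 .
\]
We have $1-P_s=\sqrt{-1}\,r\Jc_{ij}\int_0^sP_{s'}\,ds'$. Hence $(1-P_s)^3\sigma_{ij}(rD)\widetilde u$ is an integral of the operators $P_{s'}(\sigma_{ij}\sigma)(rD)$, $0\leq s'\leq3s$, applied to $r^3\Jc_{ij}^3\widetilde G$. The latter vanishes on the ball of radius $r_0/2$. Since $s\leq\kappa r_0/100$, the kernels of these operators are $O(r^\infty)$, with all their derivatives, at distances $\geq r_0/4$. By \eqref{eq:weak}, this term is $O(r^mS)$ on the ball of radius $r_0/4$. By \eqref{eq:range}, that ball contains $\Phi(B(z,t))$.

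In the other three terms, split $\widetilde u$ into its parts on and off $\Phi(\Sigma)$. The first part is controlled by the $L^2$ boundedness of $P_{ks}\sigma_{ij}(rD)$, which is uniform in $s$. Because $\|d\Phi-\mathrm{Id}\|\leq\kappa^2/100$, the bound \eqref{eq:kernel} applies, with $ks$ in place of $s$, between $\Phi(B(z,t))$ and the complement of $\Phi(\Sigma)$. So the second part is controlled by \eqref{eq:tail}. Summing over $i<j$ proves \eqref{eq:prop}.

\medskip\noindent\emph{Step 4. Induction on the scale.}
Put $\varepsilon=N^{-d-2}+e^{-\theta L/6}$. We claim that every free pair satisfying \eqref{eq:range} obeys
\begin{equation}\label{eq:chain}
A(z,t)\leq C\,\frac tr\,(\varepsilon S+\Dc)\,r^{2\theta}\om(z,t).
\end{equation}

First suppose that $t<Nre^{L/8}$. Put $t_*=te^{-L/3}$. We may assume that $N\leq e^{L/24}$, and then $t_*\leq re^{-L/6}$. Let $z''=(a'',b'')$ be within $t/2$ of $\Sigma$. By Lemma \ref{lem:band}(a),
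\[
u_2(z'')=\sum_{k,k'\geq0}c_kc_{k'}\la G,\alpha_k\otimes\beta_{k'}\ra,
\]
where $\alpha_k$ and $\beta_{k'}$ are atoms at $(a'',2^kr)$ and $(b'',2^{k'}r)$.

If $2^kr$ and $2^{k'}r$ are both at most $t/2$, we may replace $G$ by $F$. By Lemma \ref{lem:escape}, the hypotheses of Lemma \ref{lem:quad} then hold with $A_-A_+\leq C\om(z,t)$. So the pairing is at most
\[
C2^{(k+k')\theta}r^{2\theta}\big(\Dc+e^{-\theta L/6}S\,\om(z,t)\big).
\]
The remaining pairings are at most $C2^{(k+k')\theta}Sr^{2\theta}\om(z'',r)$, and $\om(z'',r)\leq C\om(z,t)$ by Lemma \ref{lem:escape}. By the rapid decay of $c_k$, their total contribution is at most $C(r/t)^{d+2}Sr^{2\theta}\om(z,t)$. Thus $|u_2(z'')|\leq C(\varepsilon S+\Dc)r^{2\theta}\om(z,t)$. By \eqref{eq:transfer} and \eqref{eq:tail}, the same bound holds for $u$ on $\Sigma$. By \eqref{eq:prop}, it holds for $A(z,t)$.

Next suppose that $t\geq Nre^{L/8}$, and put $t'=te^{-L/8}$. Cover $\Sigma$ by $O((t/t')^{2d})$ balls of radius $t'$ with centers $z'\in\Sigma$. Each pair $(z',t')$ satisfies \eqref{eq:range}. By Lemma \ref{lem:escape}, it is free and $\om(z',t')\leq C\om(z,t)$. By \eqref{eq:prop},
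\[
A(z,t)\leq C\max_{z'}A(z',t')+C\varepsilon S\,r^{2\theta}\om(z,t).
\]
After $j\leq(8/L)\log(t/r)$ such steps we reach the first case. Hence $A(z,t)\leq C^{j+1}(\varepsilon S+\Dc)r^{2\theta}\om(z,t)$, with $C$ independent of $L$. For large $L$ we have $C^j\leq t/r$, which proves \eqref{eq:chain}.

\medskip\noindent\emph{Step 5. The weight absorbs the loss.}
Suppose that $Nr\leq t\leq r_1$ and $(0,t)$ is free. By \eqref{eq:transfer}, \eqref{eq:tail}, the Cauchy--Schwarz inequality and \eqref{eq:chain},
\begin{equation}\label{eq:u1}
\sup_{|z|\leq r}|u_1(z)|\leq C(t/r)^{d+1}(\varepsilon S+\Dc)\,r^{2\theta}\om(0,t).
\end{equation}
The left side does not involve $Y$, and \eqref{eq:u1} is valid for each of the sets $Y_o$.

If there is $t\in[Nr,r_1]$ such that $(0,t)$ is free for $Y$, take the smallest one. For $Nr\leq s<t$, at least one of $V(0,s)$ and $V(\iota(0,s))$ equals $1$. Therefore $\om(0,r)\geq(t/Nr)^{\tau}\om(0,t)$.

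If there is no such $t$, then $\om(0,r)\geq(r_1/Nr)^\tau$. In that case we apply \eqref{eq:u1} with $t=r_1$ to the set $Y_{o_*}$ belonging to the center of the frame. If $L\geq R+1+\log(1/r_1)$, the pair $(0,r_1)$ is free for that set and has weight $1$.

Since $\tau=d+1$, in both cases
\[
\sup_{|z|\leq r}|u_1(z)|\leq CN^{d+1}(\varepsilon S+\Dc)\,r^{2\theta}\om(0,r).
\]
Now $N^{d+1}\varepsilon=N^{-1}+N^{d+1}e^{-\theta L/6}$. Choosing first $N$ and then $L$ large, we obtain \eqref{eq:goal} from \eqref{eq:step1}.

\medskip\noindent\emph{Step 6. Large atoms.}
If $r>r_1/N$, apply Lemma \ref{lem:quad} to the set $Y_{o_*}$, with $t_*=e^{-L/2}$. The relevant points are within distance $L/2+1$ of $o_*$. For large $L$ they are therefore at distance at least $R+1$ from $Y_{o_*}$, and we may take $A_\pm=1$. This gives
\[
|\la F,\alpha\otimes\beta\ra|\leq C\big(\Dc+(Nt_*/r_1)^\theta S\big)r^{2\theta}.
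\]
For large $L$ this implies \eqref{eq:goal}, since $\om\geq1$.
\end{proof}

\section{Local rigidity}\label{sect:rigidity}

We now return to tensor fields on $M$, lifted to $\Hb$. Put $k_1=2\tau+2d+3$, and let $p(f)$ be the supremum of $|\la F,\psi\ra|$ over all frames and all $\psi\in C_c^\infty(\{|z|<1/20\})$ with
\[
\|\psi\|_{C^{k_1}}\leq1,\qquad \int\psi\,da=0,\qquad \int\psi\,db=0 .
\]
For such $\psi$ we have $\la F,\psi\ra=\la G,\psi\ra$. So Lemma \ref{lem:john}(a), \eqref{eq:weak} and Proposition \ref{prop:main} give
\begin{equation}\label{eq:p}
p(f)\leq C\|f\|_{C^1},\qquad p(f)\leq C\Dc .
\end{equation}

\begin{lemma}\label{lem:recover}
There are $k$ and $C$ such that every solenoidal field $f$ on $M$ satisfies
\[
\|f\|_{C^1}\leq C\,p(f)^{3/4}\|f\|_{C^k}^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $\Kc$ be the Casimir operator of the isometry group of $\Hb$, acting on functions on $T^1\Hb$ and $T^1M$. We use three standard properties.
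\begin{itemize}
\item It is formally self-adjoint.
\item It preserves the functions coming from tensor fields, and acts on these fields as an elliptic operator of order two.
\item It annihilates functions that depend on only one endpoint of the geodesic. Indeed, it acts on $C^\infty(\partial\Hb)$ by a scalar, and this space contains the constants.
\end{itemize}

Let $\Psi\in C_c^\infty(T^1\Hb)$ be supported over the geodesics with $|z|<1/20$ in some frame. We use the same letter for its sum over $\Gamma$. Let $\psi(z)\,dz$ be the push-forward of the measure $(\Kc\Psi)\,dv$ to the space of geodesics. By the first and third properties, $\int\psi\,da=\int\psi\,db=0$.

Suppose that $f$ has mean zero on $T^1M$. With $\chi_T$ as in \eqref{eq:trunc},
\[
\la I(\chi_Tf),\psi\ra=\int_\Rb\int_{T^1\Hb}f(\varphi_tv)\,\chi_T(\varphi_tv)\,\Kc\Psi(v)\,dv\,dt .
\]
For large $|t|$, the distance from $o_*$ to the base point of $\varphi_tv$ differs from $|t|$ by a function with bounded derivatives on the support of $\Psi$. So, for large $T$, the functions $(\chi_T\circ\varphi_t)\Kc\Psi$ are bounded in every $C^j$, uniformly in $t$ and $T$. By exponential mixing \cite{Liv}, the inner integral is $O(e^{-c|t|})$, uniformly in $T$. Letting $T\to\infty$ and using \eqref{eq:trunc}, we get $\la F,\psi\ra=\la\Pi f,\Kc\Psi\ra$.

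For $f=g_0$, the function $\Kc F$ does not depend on the frame, by the third property. It is thus invariant under all isometries, and equals a constant $c_n$. If $\bar f$ denotes the mean of a general $f$, it follows that
\[
\la F,\psi\ra=\la\Pi f,\Kc\Psi\ra+c_n\bar f\int\Psi .
\]
Define an operator $\mathcal A$ on tensor fields by $\la\mathcal Af,h\ra=\la\Pi f,\Kc h\ra+c_n\bar f\int h$. A partition of unity on $T^1M$ gives $\|\mathcal Af\|_{H^{-k_2}}\leq Cp(f)$ for some fixed $k_2$.

By (P3) and the second property, $\mathcal A$ has order one and has a left parametrix on solenoidal fields. Its solenoidal kernel $\mathcal N$ is therefore finite dimensional and consists of smooth fields. Write $f=f_0+f_1$, where $f_0$ is the $L^2$ projection of $f$ on $\mathcal N$. Then $\|f_1\|_{H^{1-k_2}}\leq Cp(f)$. Interpolation and the Sobolev embedding give
\[
\|f_1\|_{C^1}\leq Cp(f)^{3/4}\|f\|_{C^k}^{1/4}
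\]
for large $k$.

Next, $p$ is a norm on solenoidal fields. Suppose that $p(f)=0$. Then $[a,a';b,b']_f$ vanishes for quadruples close to any given geodesic. Join $a$ to $a'$ and $b$ to $b'$ by disjoint paths, and subdivide. By additivity, the cross ratio vanishes for all quadruples of distinct points. For $x\neq\gamma^\pm$, the invariance of $f$ and \eqref{eq:cr} give $[\gamma^-,\gamma^+;x,\gamma x]_f=-2If(\gamma)$. So $f=0$ by (P2).

Since $\mathcal N$ is finite dimensional, we conclude that $\|f_0\|_{C^1}\leq Cp(f_0)\leq C(p(f)+\|f_1\|_{C^1})$. As $p(f)\leq Cp(f)^{3/4}\|f\|_{C^k}^{1/4}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Take $R$ and $L$ as in Proposition \ref{prop:main}, and let $E$ be $(R,L)$-complete.

Suppose that $If=0$ on $E$. Subtracting a potential field, we may assume that $f$ is solenoidal. By (P1) and continuity, $\Dc=0$. Then $f=0$ by \eqref{eq:p} and Lemma \ref{lem:recover}.

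Now let $g$ be close to $g_0$, with $\ell_g=\ell_{g_0}$ on $E$. By (P4) we may assume that $f=g-g_0$ is solenoidal and small in $C^k$, where $k\geq2$ is as in Lemma \ref{lem:recover}. Put $\eta=\|f\|_{C^1}$ and suppose that $\eta>0$. We first show that
\begin{equation}\label{eq:taylor}
\big|d_g(x,y)-\dist(x,y)-\tfrac12If(x,y)\big|\leq C\eta^2\dist(x,y),\qquad x,y\in\Hb .
\end{equation}
The upper bound for $d_g$ follows by computing the $g$-length of $[x,y]$. For the lower bound, the $g$-geodesic $c$ from $x$ to $y$ has $g_0$-geodesic curvature $O(\eta)$. In hyperbolic space it is therefore $O(\eta)$-close to $[x,y]$ in the $C^1$ sense. Hence the integral of $f$ along $c$, with respect to $g_0$-arclength, is $If(x,y)+O(\eta^2\dist(x,y))$. The $g$-length of $c$ is its $g_0$-length plus half of this integral, up to an error $O(\eta^2\dist(x,y))$. Its $g_0$-length is at least $\dist(x,y)$, and \eqref{eq:taylor} follows.

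Consider a quadruple that occurs in the definition of $\Dc$. By (P1) and continuity, $\cro_g=\cro_{g_0}$ on it. Let $x,x',y,y'$ lie at distance $T$ from $o_*$ on the rays to the four points. The $g$-geodesics from $x$ or $x'$ to $y$ or $y'$ pass within a bounded distance of $o_*$, and $g$ has curvature at most $-1/2$. So two of them with a common endpoint make an angle $O(e^{-cT})$ there. By the first variation formula, the four-term expression for $\cro_g$ differs from its limit by $O(e^{-cT})$. The same is true for $\cro_{g_0}$ and for \eqref{eq:cr}. Using \eqref{eq:taylor} with $T=(2/c)\log(1/\eta)$, we obtain
\[
|[a,a';\iota b,\iota b']_f|\leq C(\eta^2T+e^{-cT})\leq C\eta^{5/3}.
\]
Raise this bound to the power $3/4$, and multiply it by the bound of Lemma \ref{lem:john}(a) raised to the power $1/4$. Since $\theta=1/8$, the result is $\Dc\leq C\eta^{3/2}$. By \eqref{eq:p} and Lemma \ref{lem:recover},
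\[
\eta\leq C\eta^{9/8}\|f\|_{C^k}^{1/4}.
\]
This is impossible if $\|f\|_{C^k}$ is small. Hence $f=0$.
\end{proof}

\section{Two examples of complete sets}\label{sect:examples}

It remains to construct $(R,L)$-complete sets for given large $R$ and $L$. We use repeatedly that a convex set at distance at least $R$ from $y$ is seen from $y$ under an angle $O(e^{-R})$.

\subsection{Geodesics avoiding an open set}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $v_0$ be recurrent, and let $\Wc\subset T^1\Hb$ be the set of lifts of $\pm v_0$. Let $T>L$ be large. For $w\in\Wc$, let $c_w$ be the geodesic with $\dot c_w(0)=w$, and let $w^+$ be its forward endpoint. Let $H_w$ be the half-space of points whose projection to $c_w$ lies in $c_w([T,\infty))$. Given $o$, let $\Wc_o$ consist of those $w$ for which $o$ projects into $c_w((-\infty,0])$, and put
\[
Y_o=\bigcup_{w\in\Wc_o}H_w .
\]
For $w\in\Wc_o$, every geodesic from $o$ to $H_w$ passes within a bounded distance of $c_w(0)$ and of $c_w(T)$. So the union is locally finite. Also $\dist(o,Y_o)\geq T$.

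\medskip\noindent\emph{Sparseness.}
Let $\dist(y,Y_o)\geq R$. We may assume that $y\neq o$. As the first cone we take the one of angular radius $e^{-R/2}$ about the direction from $y$ to $o$. Call $w\in\Wc_o$ \emph{lateral} if $H_w$ meets $B(y,L)$ and is not contained in this cone.

For lateral $w$, the angle at $y$ between $o$ and $w^+$ is at least $e^{-R/2}/2$. So the ray from $o$ to $w^+$ contains a point $y_1$ within $R/2+C$ of $y$. This point is outside $H_w$ and within $L+R$ of it. Along this ray, before it enters $H_w$, the distances to $H_w$ and to $c_w(T)$ differ by a bounded amount. Hence $\dist(y,c_w(T))\leq L+2R+C$.

Let $w$ and $w'$ be lateral. In this paragraph, bounds depend on $R$ and $L$ but not on $T$. The points $c_w(T)$ and $c_{w'}(T)$ are a bounded distance apart. The points $c_w(0)$ and $c_{w'}(0)$ lie near the segments from $o$ to them, at distance $T$ from the far ends, so they too are a bounded distance apart. It follows that $w^+$ and $w'^+$ are seen from $c_w(0)$ under an angle $O(e^{-T})$. Up to the action of $\Gamma$, only finitely many pairs in $\Wc$ have base points a bounded distance apart. Therefore $w^+=w'^+$ once $T$ is large.

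All lateral half-spaces thus have a common ideal point, and they lie in one cone of angular radius $Ce^{-R}\leq e^{-R/2}$. So $Y_o$ is $(R,L)$-sparse.

\medskip\noindent\emph{Choice of $U$.}
Let $\epsilon=ce^{-T}$, with a small absolute constant $c$. If a geodesic has a velocity vector within $3\epsilon$ of a lift $w$ of $v_0$, its endpoints lie in the interiors of the ideal boundaries of $H_{-w}$ and $H_w$. At least one of $\pm w$ belongs to $\Wc_o$. Hence every geodesic with both endpoints in $Z(Y_o)$ projects to an orbit that avoids $B(v_0,3\epsilon)$.

By the specification property \cite{Bowen}, there is $T_0$ such that every orbit segment, of any length $2t$, is $\epsilon$-shadowed by a periodic orbit with period in $[2t,2t+T_0]$. Since $v_0$ is recurrent, there is $t_1>T_0$ with $\varphi_{t_1}v_0\in B(v_0,\epsilon)$. Put
\[
U=B(v_0,\epsilon)\cap\varphi_{-t_1}B(v_0,\epsilon).
\]
This is an open neighborhood of $v_0$, and it does not depend on $o$.

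\medskip\noindent\emph{Completeness.}
Let $a,a',b,b'\in Z(Y_o)$ be distinct. For large $t$, choose $\gamma_1$ and $\gamma_2$ whose axes shadow the segments $[-t,t]$ of the geodesics $(a,b)$ and $(a',b')$ in this way. As $t\to\infty$,
\[
(\gamma_1^-,\gamma_2^-;\gamma_1^+,\gamma_2^+)\to(a,a';b,b').
\]
The two periodic orbits can visit $B(v_0,2\epsilon)$ only during time intervals of length at most $T_0$, separated by at least $2t$.

The geodesic $(\gamma_1^-,\gamma_2^+)$ converges to $(a,b')$, which avoids $B(v_0,3\epsilon)$. Outside a time interval independent of $t$, it is $\epsilon/2$-close to one of the two axes. So, for large $t$, it can visit $B(v_0,3\epsilon/2)$ only during intervals of length at most $T_0$, separated by at least $t$. The same holds for $(\gamma_2^-,\gamma_1^+)$.

If $t>t_1$, none of these four orbits visits $B(v_0,3\epsilon/2)$ at two times that differ by $t_1$. For large $k$, every segment of length $t_1$ of the closed geodesic of $\gamma_1^k\gamma_2^k$ is $\epsilon/2$-close to a segment of one of the four orbits. Thus the classes of $\gamma_1^k$, $\gamma_2^k$ and $\gamma_1^k\gamma_2^k$ belong to $E_U$. So $E_U$ is $(R,L)$-complete, and Theorem \ref{thm:criterion} applies.
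\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $v_0$ be recurrent and not periodic, and let $U$ be given by Theorem \ref{thm:main}(a). Let $U_j\subset U$ be open neighborhoods shrinking to $v_0$. If the corollary fails, there are $g_j\in\mathcal G$, not isometric to $g_0$, with $\ell_{g_j}=\ell_{g_0}$ on $E_{U_j}$. Passing to a subsequence, we may assume that $g_j\to g\in\mathcal G$. Every class lies in $E_{U_j}$ for large $j$, so $\ell_g=\ell_{g_0}$.

By \cite{Ham,BCG}, a negatively curved metric with the marked length spectrum of $g_0$ satisfies $\phi^*g=g_0$ for a diffeomorphism $\phi$ homotopic to the identity. Then $\phi^*g_j\to g_0$ in $C^\infty$, and $\ell_{\phi^*g_j}=\ell_{g_0}$ on $E_U$. This contradicts Theorem \ref{thm:main}(a).
\end{proof}

\subsection{Quasiconvex subgroups of infinite index}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We first choose a closed convex set $X\subset\Hb$ whose complement has two components, and whose stabilizer $P<\Gamma$ acts cocompactly on $X$ and is separable in $\Gamma$. If $M$ contains a closed immersed totally geodesic hypersurface, let $X$ be a lift of it. Separability is then proved in \cite{Ber}. If $n=3$, let $X$ be the convex hull of the limit set of a quasi-Fuchsian surface subgroup. Such a subgroup exists by \cite{KM}, and $P$ is separable by \cite{Agol}.

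Let $L'=2(L+\operatorname{diam}M)+1$. Only finitely many double cosets $P\gamma P$ satisfy $\dist(X,\gamma X)\leq L'$. By separability, there is a subgroup $\Gamma'\supset P$ of finite index which meets none of them except $P$. The $\Gamma'$-translates of $X$, which we call walls, are then more than $L'$ apart. Let $\Oc$ be a component of the complement of the walls, and let $H$ be its stabilizer in $\Gamma'$. Since $\Hb/\Gamma'$ is compact, $H$ acts cocompactly on $\overline\Oc$.

A segment with endpoints in $\Oc$ cannot cross a wall, because the walls are convex. Each wall lies within a bounded distance of either of its sides. So $\Oc$ is quasiconvex, and hence so is $H$. The limit set of $H$ is the ideal boundary of $\Oc$. It misses the open disc behind any adjacent wall, so $H$ has infinite index.

Put $Y=\Hb\setminus\Oc$, and let $\dist(y,Y)\geq R$. The ball $B(y,L)$ meets at most one wall, and any segment from $y$ to a point of $Y\cap B(y,L)$ meets that wall. Hence $Y\cap B(y,L)$ lies in a cone of angular radius $Ce^{-R}\leq e^{-R/2}$. So $Y$ is $(R,L)$-sparse.

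A point $o_0\in\Oc$ at distance $L'/2$ from a wall satisfies $\dist(o_0,Y)\geq L+\operatorname{diam}M$. Given $o$, choose $\gamma\in\Gamma$ with $\dist(o,\gamma o_0)\leq\operatorname{diam}M$, and put $Y_o=\gamma Y$. Then $\dist(o,Y_o)\geq L$, and $Z(Y_o)$ lies in the limit set of $\gamma H\gamma^{-1}$. The pairs of fixed points of elements of this group are dense among the pairs of points of its limit set. Thus the classes of the nontrivial elements of $H$ form an $(R,L)$-complete set, and Theorem \ref{thm:criterion} applies.
\end{proof}

\end{document}
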